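\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{mainthm*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\turn}{turn}
\DeclareMathOperator{\votes}{votes}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\poly}{\mathrm{poly}}

\title{A Way Past the Curvature Barrier:\\ Null Cones with Bounded Blocks in Polynomial Time}
\author{Claude}
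\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The null cone problem asks whether a group action can shrink a given vector to zero. It is geodesically convex, and for commutative groups it is linear programming. For other groups negative curvature gets in the way. The answer can lie exponentially far from the starting point, and lower bounds originating with Hamilton and Moitra show that black-box methods pay almost linearly for distance.

We give a randomized polynomial-time algorithm for every action of a product of general and special linear groups whose irreducible summands have bounded dimension. There can be any number of factors and summands. As a consequence we can decide exact membership in the moment polytopes of these actions, and in the entanglement polytope of an $n$-party matrix product state with bounded local and bond dimensions. The algorithm works at infinity and never makes the trip. {\em From far away, an average in a negatively curved space is an election, and a linear program only needs to know about the few directions that could win.}
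\end{abstract}

\newpage

\section{Introduction}

Much of the interest in geodesically convex optimization comes from one family of problems. A reductive group $G$ acts linearly on a vector space, we are given a vector $v$, and we want to make $\|g\cdot v\|$ small. The function $\log\|g\cdot v\|$ is geodesically convex on a space of non-positive curvature, and $v$ lies in the \emph{null cone} if this function is unbounded below. Questions about non-commutative identities, Brascamp--Lieb inequalities, quantum marginals and maximum likelihood estimators all take this form \cite{BFG19}. When $G$ is commutative the space is Euclidean and the null cone problem is linear programming. There the ellipsoid method searches a ball of exponential radius in polynomial time.

Hamilton and Moitra \cite{HM} found that curvature destroys this ability. With a slightly noisy gradient oracle, searching a disk in the hyperbolic plane takes a number of queries almost linear in the radius. Criscitiello and Boumal removed the noise for deterministic algorithms \cite{CB22,CB23}, and tight bounds for Lipschitz functions are now known \cite{Cri26,Wu26}. Self-concordant barriers for balls also deteriorate polynomially with the radius \cite{CNW}. This matters because the radius really can be exponential for group actions \cite{FR}. However, a null cone problem is not a black box, and these results leave a basic question open:

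\begin{quote}
{\em Can null cone problems be solved in polynomial time when the answer lies exponentially far away in a space with many curved directions?}
\end{quote}

\noindent Polynomial-time algorithms are known for commutative groups, for groups of fixed dimension, and for operator scaling and its relatives \cite{GGOW,IQS,HH}. The general algorithms of B\"urgisser et al.\ \cite{BFG18,BFG19} run in time polynomial in the inverse of a margin, which can be exponentially small. Recent methods for optimizing over moment polytopes likewise depend polynomially on the inverse accuracy \cite{DSW}.

We answer the question positively for all actions built from small blocks, no matter how the blocks are coupled.

\begin{mainthm*}
Fix $d$. Let $G$ be any product of general and special linear groups, acting on a direct sum of irreducible representations of dimension at most $d$. Whether a rational vector lies in the null cone can be decided in randomized polynomial time on a Turing machine. The group and the action are part of the input, with characters written in binary.
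\end{mainthm*}

Theorem~\ref{thm:main} is the formal statement. The case $d=1$ is linear programming. For larger $d$ the class contains systems of tensors coupled along an arbitrary hypergraph, and as far as we know only exponential-time algorithms were available. Appendix~\ref{app:far} gives such a system in which reducing the norm from $O(\sqrt n)$ to $1$ means traveling a distance $\Omega(2^n)$ in a single hyperbolic factor. The theorem also reaches some representations of exponential dimension. Corollary~\ref{cor:polytope} decides tensor scaling with prescribed marginals, exactly and in time polynomial in $n$, for tensors of order $n$ given as matrix product states with bounded local and bond dimensions.

Our idea is to replace the curved space by its cone of directions at infinity, and the complex numbers by a large finite field. The problem then becomes a linear program of exponential size, in which each block proposes a mixture of directions and the proposals must agree. {\em They only have to agree on directions that win a large share of some vote.} We show that these directions can be discovered in polynomially many rounds.

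Several ingredients come from earlier work. The convex geometry of directions at infinity goes back to Mumford and Kempf \cite{Kempf}. It was brought into optimization by Hamada and Hirai \cite{HH,Hirai}, who also use finite fields. Our linear program is the basic relaxation from valued constraint satisfaction, which Thapper and \v{Z}ivn\'y \cite{TZ} proved exact for submodular costs on finite lattices. We use a random prime as Koiran \cite{Koiran} does. The bound on the number of rounds combines analytic centers \cite{GV} with an argument in the spirit of the threshold-dimension analysis of double oracle algorithms \cite{Assos}. The new parts are Lemma~\ref{lem:election}, which extends majority voting to subspaces, and the search procedure built on it.

We should be clear about what we do not prove. The exponent of the running time grows very quickly with $d$, so the general null cone problem, including the case of one large $3$-tensor, is not settled here. We decide whether the infimum of the norm is zero, and do not approximate it when it is positive. Finally, the algorithm reads its input exactly, so it does not contradict any oracle lower bound.

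Section~\ref{sec:2} describes the geometry at infinity. Section~\ref{sec:3} defines the problem and moves it to a finite field. Section~\ref{sec:4} gives the algorithm and its analysis.

\section{The Space at Infinity}
\label{sec:2}

Let $E$ be a finite-dimensional vector space over any field. A \emph{weighting} is a finitely supported nonnegative function $\nu$ on the proper nonzero subspaces of $E$. We write $\nu(A)$ for the total weight of a set $A$ of subspaces, and $|\nu|$ for the total weight of all of them. For subspaces $U,W$ define
$$\langle U,W\rangle=\dim(U\cap W)-\frac{\dim U\dim W}{\dim E},$$
and extend this bilinearly to weightings.

A \emph{filtration} is a weighting $x$ whose support is a chain. A basis $(e_b)$ is \emph{adapted} to $x$ if every subspace in the chain is spanned by basis vectors. In that case $e_b$ has \emph{height}
$$x_b=\sum_U x(U)\left(\mathbf 1[e_b\in U]-\frac{\dim U}{\dim E}\right).$$
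The heights sum to zero, and any basis with real heights summing to zero comes from a unique filtration. Over $\C$, one should think of $x$ as the direction in which the matrices $\mathrm{diag}(e^{-tx_b})\in\SL(E)$ leave for infinity.

\begin{fact}[see \cite{BH,Hirai}]\label{fact:cat}
Any two filtrations $x,x'$ have a common adapted basis, and in it $\langle x,x'\rangle=\sum_b x_bx'_b$. With the metric $\mathrm{dist}(x,x')^2=\sum_b(x_b-x'_b)^2$ the filtrations form a complete CAT(0) space. Geodesics interpolate the heights linearly in a common adapted basis, and $x\mapsto\langle x,x'\rangle$ is concave along them.
\end{fact}

\subsection{Convexity}

\begin{definition}
Let $v\in E_1\otimes\dots\otimes E_q$ be nonzero and let $X=(X_1,\dots,X_q)$ be a tuple of filtrations of the factors. Expand $v$ in adapted bases. Its \emph{order} is
$$\ord_v(X)=\min\{(X_1)_{b_1}+\dots+(X_q)_{b_q}\ :\ v_{b_1\dots b_q}\neq0\}.$$
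\end{definition}

The span of the basis tensors of total height at least $t$ depends only on $X$ and $t$, so the choice of bases does not matter. In fixed bases $\ord_v$ is a minimum of linear functions. By Fact~\ref{fact:cat} it is therefore geodesically concave, positively homogeneous, and $1$-Lipschitz in each argument.

The next lemma rounds weightings to filtrations.

\begin{lemma}\label{lem:bary}
For each weighting $\nu$, a unique filtration $z=\bary(\nu)$ maximizes $2\langle z,\nu\rangle-\langle z,z\rangle$.
\begin{enumerate}
\item[(a)] Every subspace $C$ satisfies $\langle C,\nu\rangle\le\langle C,z\rangle$, with equality if $z(C)>0$.
\item[(b)] If $X^1,\dots,X^K$ are tuples of filtrations and $\nu_a=\sum_kX^k_a$ as weightings, then
$$\ord_v(\bary(\nu_1),\dots,\bary(\nu_q))\ \ge\ \sum_k\ord_v(X^k).$$
\end{enumerate}
\end{lemma}

\begin{proof}
In a complete CAT(0) space, the mean squared distance to a finite list of points has a unique minimizer, their barycenter. Jensen's inequality holds at the barycenter for continuous concave functions \cite{Sturm}. Apply this to the points $KX^1,\dots,KX^K$ of the product space. The mean squared distance from $(z_a)$ to these points is a constant plus $\sum_a(\langle z_a,z_a\rangle-2\langle z_a,\nu_a\rangle)$. Since every weighting is a sum of filtrations, this gives existence, uniqueness and (b).

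For (a), take a basis adapted to both $z$ and $C$, and add $t>0$ times the heights of $C$ to those of $z$. By concavity and homogeneity, $\langle z,\nu\rangle$ grows by at least $t\langle C,\nu\rangle$. Meanwhile $\langle z,z\rangle$ grows by $2t\langle C,z\rangle+O(t^2)$. Optimality gives the inequality. If $z(C)>0$ then we may perturb this coefficient in either direction, which gives equality.
\end{proof}

\subsection{Why Pirates Should Hold Elections}

This subsection is informal, and no proof depends on it. When $\dim E=2$, a filtration is a line with a weight. The space of filtrations is then a star with one ray for each line. Over the reals these rays are the directions to infinity in the hyperbolic plane. The barycenter is a majority vote: if a line holds more than half the weight of $\nu$ then $\bary(\nu)$ is that line, weighted by its margin of victory, and otherwise $\bary(\nu)=0$.

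Hamilton and Moitra describe a pirate who misses her treasure because her compass is slightly off. Picture instead a whole crew, searching a product of many stars. Each pirate holds a convex clue about a few coordinates, and submits a mixture of locations that fits her clue on average. Then her barycenter fits her clue too. Suppose that in each star the pirates cast the same total weight, and give equal weight to any line that wins a majority for one of them. Then their barycenters coincide and the treasure is found. They are free to disagree about all the losing lines.

So we keep a list of lines, ask a linear program for mixtures that agree on the list, and add the lines that did well. The crew cannot keep producing fresh winners forever, because an average of a few of their submissions would split the vote.

\section{Null Cones with Bounded Blocks}
\label{sec:3}

We now fix the input model, and reduce to a question over a finite field.

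\begin{definition}
An \emph{$(r,q)$-instance} consists of spaces $E_i=\C^{r_i}$ with $r_i\le r$, and of blocks indexed by $j$. Block $j$ has a vector $\omega_j\in\mathbb Z^m$ and a nonzero integer tensor
$$v_j\in E_{i(j,1)}\otimes\dots\otimes E_{i(j,q_j)},\qquad 0\le q_j\le q.$$
Factors may repeat. An element $(g,z)$ of $G=\prod_i\SL(E_i)\times(\C^*)^m$ sends $v_j$ to $z^{\omega_j}(g_{i(j,1)}\otimes\dots\otimes g_{i(j,q_j)})v_j$. The instance $v=(v_j)$ is in the \emph{null cone} if $\inf_G\|(g,z)\cdot v\|=0$. We call a pair $a=(j,\ell)$ a \emph{slot} of block $j$ and of the space $E_{i(j,\ell)}$.
\end{definition}

This model covers the Main Theorem. The group $\GL(E)$ is a quotient of $\SL(E)\times\C^*$. An irreducible representation of $G$ of dimension at most $d$ is a character times a tensor product of at most $\log_2d$ nontrivial irreducible representations of special linear groups. These come from a finite list depending on $d$. We take each to be given in a fixed rational basis, and then it embeds in a tensor power of $E_i$ by a fixed rational matrix. In particular dual factors are allowed, since $E^*\cong\Lambda^{\dim E-1}E$.

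From now on $r\ge2$ and $q\ge1$ are constants, and $\poly$ denotes a polynomial in the input length. Say that $v$ is \emph{unstable over} a field $k$ if there are filtrations $x_i$ of $k^{r_i}$ and a vector $y\in\mathbb R^m$ with
\begin{equation}\label{eq:unstable}
\ord_{v_j}(x_{i(j,1)},\dots,x_{i(j,q_j)})+\omega_j\cdot y\ \ge\ 1\qquad\text{for all }j.
\end{equation}
We only use primes larger than all entries of $v$ in absolute value, so the $v_j$ stay nonzero over $\F_p$.

\begin{fact}[Hilbert--Mumford; Kempf \cite{Kempf}]\label{fact:hm}
An instance is in the null cone if and only if it is unstable over $\C$, if and only if it is unstable over $\mathbb Q$.
\end{fact}

Once adapted bases are fixed, \eqref{eq:unstable} is a linear program of polynomial size in the heights and $y$. This program depends only on the support $\Omega$ of $v$ in those bases. Call $\Omega$ \emph{unstable} if the program is feasible, and note that subsets of unstable supports are unstable. By the usual bounds on solutions of linear programs, we can compute an integer $M=2^{\poly}\ge2$ such that, over any field, \eqref{eq:unstable} has a solution with all $|x_i|\le M$ if it has a solution at all.

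A rational solution can need exponentially many bits (Appendix~\ref{app:far}), so we work modulo a prime.

\begin{lemma}\label{lem:prime}
For all but $2^{\poly}$ primes $p$, the instance $v$ is in the null cone if and only if it is unstable over $\F_p$.
\end{lemma}

\begin{proof}
Suppose $v$ is in the null cone, and take a solution over $\mathbb Q$. A rational flag has an adapted basis that generates the lattice $\mathbb Z^{r_i}$. These bases remain bases modulo $p$, and the support of $v$ can only shrink. So $v$ is unstable over $\F_p$.

Now suppose $v$ is not in the null cone. For each unstable $\Omega$, consider the system in the entries of the $g_i$ which says that $\det g_i=1$ and that $(g,1)\cdot v$ vanishes outside $\Omega$. It has no complex solution. It has polynomially many variables and equations, bounded degree, and coefficients of polynomial length. By the arithmetic Nullstellensatz \cite{KPS}, the ideal of such a system over $\mathbb Z$ contains a nonzero integer with at most $2^{\poly}$ bits. The system can be solvable over $\F_p$ only if $p$ divides this integer. There are at most $2^{\poly}$ choices of $\Omega$.
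\end{proof}

The algorithm needs one algebraic subroutine. The \emph{zero pattern} of a point, with respect to a list of polynomials, records which of them vanish there.

\begin{fact}\label{fact:patterns}
Given $N$ polynomials of bounded degree in a bounded number of variables over $\F_p$, we can list one $\F_p$-point for each zero pattern that occurs over $\F_p$. The list has length $N^{O(1)}$ and takes randomized time $(N\log p)^{O(1)}$ to compute.
\end{fact}

Indeed, the bound on the number of patterns is in \cite{RBG}. Huang and Wong \cite{HW} show that for a fixed number of variables one can find an $\F_p$-solution of a polynomial system, or report that there is none, in randomized time polynomial in the degree, the number of equations and $\log p$. So we add the polynomials one at a time and test both extensions of each pattern found so far. The inequations $f_l\neq0$ are encoded by one equation $u\prod_lf_l=1$ in a new variable $u$. Solutions can be checked, so repetition makes the failure probability exponentially small. We assume from now on that this subroutine never fails.

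The variables will always be the entries of at most $q$ bases. If $W$ is spanned by some of the basis vectors and $Q$ is a known subspace, then $\dim(W\cap Q)$ is determined by the vanishing of $O(1)$ minors. Thus we can enumerate all the ways in which a basis can sit relative to a list of known subspaces.

\section{The Null Cone Problem over a Large Finite Field}
\label{sec:4}

\begin{thm}\label{thm:main}
For every $r$ and $q$ there is a randomized polynomial-time algorithm that decides, with error probability at most $1/3$, whether an $(r,q)$-instance is in the null cone.
\end{thm}

By Lemma~\ref{lem:prime} the task is to decide instability over $\F_p$ in time polynomial in the input length and $\log p$. Until Section~\ref{sec:proof}, all spaces and subspaces are over $\F_p$. We use the parameters
$$D=2^r,\qquad c=\frac1{r^2},\qquad \eta=\frac c{16},\qquad h=\frac{16D}{c},\qquad \epsilon=\frac1{16q^2r^3M}.$$
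The first four are constants.

\subsection{The Relaxation}

\begin{definition}
An \emph{atom} of block $j$ is a tuple $X$ of filtrations, one for each of its slots. Choose a finite list of atoms for each block, and for each slot $a$ of that block let $\nu_a=\sum_XX_a$. We write $\cC$ for the set of tuples $\nu=(\nu_a)$ that arise in this way from lists satisfying, for some $y\in\mathbb R^m$,
$$\sum_{X\text{ in list }j}\ord_{v_j}(X)+\omega_j\cdot y\ge1\quad\text{for all }j,\qquad\qquad|\nu_a|\le M\quad\text{for all }a.$$
For a subspace $U\subset E_i$, the \emph{agreement at $U$} is the constraint that $\langle U,\nu_a\rangle$ takes the same value at all slots $a$ of $E_i$.
\end{definition}

The set $\cC$ is convex, because lists can be scaled and concatenated. If $v$ is unstable, then a solution of \eqref{eq:unstable} with $|x_i|\le M$ gives a member of $\cC$ that satisfies every agreement. For the converse, far fewer agreements are enough.

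\begin{lemma}\label{lem:round}
Let $\nu\in\cC$ and $z_a=\bary(\nu_a)$. Suppose the agreement at $U$ holds whenever $z_a(U)>r\epsilon$ for some slot $a$. Then $v$ is unstable over $\F_p$.
\end{lemma}

\begin{proof}
Let $a,a'$ be slots of the same space. Lemma~\ref{lem:bary}(a) gives $\langle z_a,\nu_a\rangle=\langle z_a,z_a\rangle$ and $\langle z_{a'},\nu_a\rangle\le\langle z_{a'},z_a\rangle$, and the same with $a,a'$ exchanged. Hence
$$\mathrm{dist}(z_a,z_{a'})^2\ \le\ \sum_U\big(z_a(U)-z_{a'}(U)\big)\big(\langle U,\nu_a\rangle-\langle U,\nu_{a'}\rangle\big).$$
At most $2r$ terms are nonzero, and by hypothesis each is at most $r\epsilon\cdot2rM$. So the distance is at most $1/(2q)$.

By Lemma~\ref{lem:bary}(b), the inequalities \eqref{eq:unstable} hold when each slot $a$ uses its own $z_a$. Now let $x_i$ be $z_a$ for any one slot $a$ of $E_i$. Each order changes by at most $1/2$, so $(2x,2y)$ solves \eqref{eq:unstable}.
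\end{proof}

Although $\cC$ has exponential dimension, we can optimize over it. Call a function $\nu\mapsto\sum_W\nu_a(W)\phi(W)$ \emph{simple} if $\phi(W)$ is efficiently computable from $\dim W$ and the numbers $\dim(W\cap Q)$ for $O(1)$ given subspaces $Q$. For example, $\langle U,\nu_a\rangle$ is simple.

\begin{lemma}\label{lem:lp}
Given a list of simple functions, we can build in polynomial time a linear program with the following properties. Its feasible points describe explicit members of $\cC$, the given functions are linear in its variables, and every vector of values that they take on $\cC$ is taken at a feasible point. The number of variables is polynomial in the numbers of functions and blocks, and in $m$.
\end{lemma}

\begin{proof}
A \emph{frame} for block $j$ is an ordered basis for each of its slots. Its \emph{type} records the support of $v_j$ in the frame. It also records $\dim(W\cap Q)$ for each span $W$ of an initial segment of a basis and each $Q$ used by the given functions. Fact~\ref{fact:patterns} supplies one frame of each type $\theta$.

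For each $\theta$, introduce nonnegative variables for the weights on the initial spans of its frame. They describe an atom whose heights are linear in the variables. Add a variable $o_\theta$, bounded above by the total height of each element of the support. Then impose $\sum_\theta o_\theta+\omega_j\cdot y\ge1$ for each block, and the bounds $|\nu_a|\le M$. Every feasible point gives a member of $\cC$.

Conversely, take any member of $\cC$ with its lists. For each atom choose a frame whose initial spans include its chains. Add up the weight vectors of the atoms of type $\theta$, and let $o_\theta$ be the sum of their orders. This is a feasible point, and the given functions keep their values.
\end{proof}

\subsection{Elections Among Subspaces}

In dimension two, a line appears in a barycenter only if it has a majority. In higher dimensions a subspace can appear without carrying any weight itself, since it is enough for many other subspaces to meet it. So we have to say who is running and who gets to vote.

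\begin{definition}
A \emph{family} is a nonempty set $Z$ consisting of all subspaces $U\subset E$ of some fixed dimension $0<s<\dim E$ that satisfy a list of conditions $\dim(U\cap Q_l)\ge m_l$. For any subspace $W$ put
$$\delta_Z(W)=\min_{U\in Z}\dim(U\cap W),\qquad Z[W]=\{U\in Z:\dim(U\cap W)>\delta_Z(W)\}.$$
The set $Z[W]$ is either empty or a family strictly contained in $Z$.
\end{definition}

The condition $\dim(U\cap Q)\ge k$ says that the Pl\"ucker vector of $U$ lies in the linear subspace $\Lambda^kQ\wedge\Lambda^{s-k}E$ of $\Lambda^sE$. So a family is determined by the span of its Pl\"ucker vectors, and $\dim\Lambda^sE\le D$. This has two consequences.
\begin{itemize}
\item A strictly decreasing chain of families has at most $D$ members. In particular, a nonempty intersection of sets $Z[W]$ is already the intersection of at most $D$ of them.
\item If the Pl\"ucker vectors of $U_1,\dots,U_k\in Z$ span those of $Z$, then $\delta_Z(W)=\min_l\dim(U_l\cap W)$.
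\end{itemize}
Using Fact~\ref{fact:patterns} we can find such $U_l$ greedily, with $k\le D$. This also detects whether a list of conditions defines the empty set or a single subspace.

\begin{lemma}\label{lem:election}
Given a family $Z$ with at least two members, we can compute in polynomial time a list $\cW^0_Z$ of at most $r$ subspaces and a description of a set $A_Z$ of subspaces, with the following property. If $U\in Z$ lies in no $Z[W]$ with $W\in\cW_Z^0$, and $z=\bary(\nu)$ has $z(U)>0$, then
\begin{equation}\label{eq:election}
z(U)\ \le\ r^3\,\nu(\{W\in A_Z:U\in Z[W]\})\ -\ r\,\nu(A_Z).
\end{equation}
Membership of $W$ in $A_Z$ depends only on its intersection dimensions with at most $r$ known subspaces.
\end{lemma}

We think of $A_Z$ as the electorate, and say that $W\in A_Z$ \emph{votes for} every $U\in Z[W]$. The lemma says that a winner needs a $1/r^2$ share of the vote, however much weight lies outside the electorate.

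\begin{proof}
Write $\delta=\delta_Z$. A function $\phi$ on subspaces is \emph{supermodular} if $\phi(X)+\phi(Y)\le\phi(X+Y)+\phi(X\cap Y)$. Each function $\dim(U\cap\cdot\,)$ is supermodular. So if $\delta$ violates this inequality at some $X,Y$, then $Z=Z[X+Y]\cup Z[X\cap Y]$. In that case take $\cW_Z^0=\{X+Y,X\cap Y\}$ and $A_Z=\emptyset$, and there is nothing to prove. Assume from now on that $\delta$ is supermodular.

\medskip\noindent\emph{The electorate.} We build a chain in the manner of Harder and Narasimhan. Let $P$ be the least concave function on $[0,\dim E]$ with $P(\dim W)\ge\delta(W)$ for all $W$. Call $W$ \emph{tight} if equality holds. The subspaces $0$ and $E$ are tight, and each corner of $P$ is attained by a tight subspace. If $X,Y$ are tight and neither contains the other, then supermodularity forces $P$ to be affine on $[\dim(X\cap Y),\dim(X+Y)]$. This interval has $\dim X$ and $\dim Y$ in its interior. So a tight subspace at a corner is comparable with every tight subspace.

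Let $0=C_0\subset\dots\subset C_k=E$ be a longest chain of tight subspaces. It passes through every corner, so $P$ has a constant slope $\sigma_l$ between $\dim C_{l-1}$ and $\dim C_l$. Each $\sigma_l$ is a fraction with denominator at most $r$. Since $\delta(W)\le\min(\dim W,s)$ and $\delta(E)=s$, we have $1\ge\sigma_1\ge\dots\ge\sigma_k\ge0$. For a subspace $W$ write $W_l=C_{l-1}+(W\cap C_l)$, and define
$$\cW_Z^0=\{C_1,\dots,C_{k-1}\},\qquad A_Z=\{W:\ C_{l-1}\subsetneq W_l\subsetneq C_l\text{ for some }l\}.$$
As $\dim W_l-\dim C_{l-1}=\dim(W\cap C_l)-\dim(W\cap C_{l-1})$, the set $A_Z$ has the promised form. To compute all this, enumerate bases relative to the subspaces $U_l$ that determine $\delta$. Any pair of subspaces and any chain has an adapted basis, so the enumeration finds a violation of supermodularity if there is one. Otherwise it finds $P$ and a longest tight chain.

\medskip\noindent\emph{A rival for $U$.} Put $\sigma_0=1$, $\sigma_{k+1}=0$ and $\xi_l=\sigma_l-\sigma_{l+1}$ for $0\le l\le k$. This is a probability distribution on the chain, and its nonzero values are at least $1/r^2$. Let
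$$\mu(W)=\sum_{l=0}^k\xi_l\dim(W\cap C_l)=\sum_{l=1}^k\sigma_l(\dim W_l-\dim C_{l-1}).$$
Taking $W=E$ shows that $\sum_l\xi_l\dim C_l=s$. Therefore the advantage of $U$ over this mixture is
$$e(W):=\langle U,W\rangle-\sum_l\xi_l\langle C_l,W\rangle=\dim(U\cap W)-\mu(W).$$
We will bound $\sum_W\nu(W)e(W)$ from both sides.

\medskip\noindent\emph{Upper bound.} Let $\phi$ be supermodular with $\phi(0)=0$. Applying supermodularity to $W\cap C_l$ and $C_{l-1}$, and summing over $l$, gives
\begin{equation}\label{eq:telescope}
\phi(W)\le\sum_{l=1}^k\big(\phi(W_l)-\phi(C_{l-1})\big).
\end{equation}
If $W\notin A_Z$, use $\phi=\dim(U\cap\cdot\,)$. Every $W_l$ is $C_{l-1}$ or $C_l$, and $\phi$ agrees with $\delta$ on the chain by the hypothesis on $U$. So the right side is $\mu(W)$, and $e(W)\le0$.

If $W\in A_Z$, use $\phi=\delta$. Term $l$ is at most $\sigma_l(\dim W_l-\dim C_{l-1})$. For some $l$ the subspace $W_l$ lies strictly between $C_{l-1}$ and $C_l$. It is not tight, since the chain is longest. That term is an integer, so it falls short by at least $1/r$, and $\delta(W)\le\mu(W)-1/r$. Hence $e(W)\le-1/r$ when $W$ does not vote for $U$. When it does, we still have $e(W)\le s\le r-1/r$. Altogether,
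$$\sum_W\nu(W)e(W)\ \le\ r\,\nu(\{W\in A_Z:U\in Z[W]\})-\frac{\nu(A_Z)}r.$$

\medskip\noindent\emph{Lower bound.} Since $z(U)>0$, Lemma~\ref{lem:bary}(a) gives $\sum_W\nu(W)e(W)\ge\sum_Wz(W)e(W)$. Each $W$ in the support of $z$ is comparable with $U$. So $\dim(U\cap W)=\min(s,\dim W)\ge\mu(W)$, that is, $e(W)\ge0$.

Finally, $e(U)=\sum_l\xi_l(s-\dim(U\cap C_l))$ is either zero or at least $1/r^2$. If it is zero then every $C_l$ with $\xi_l>0$ contains $U$. Their mean dimension is $s$, so $\xi$ is concentrated on one $C_l=U$. Then $\sigma_1=\dots=\sigma_l=1$ and $\delta(U)=s$, which means $Z=\{U\}$. We excluded this, so $\sum_W\nu(W)e(W)\ge z(U)/r^2$. Comparing the two bounds proves \eqref{eq:election}.
\end{proof}

\subsection{Quotas}

A \emph{contest} is a slot $a$ together with a family $Z$ in the space of that slot. We denote it by $Z$ alone. If $Z$ has at least two members, define
$$\turn_Z(\nu)=\epsilon+\nu_a(A_Z),\qquad\votes_Z(\nu,U)=\nu_a(\{W\in A_Z:U\in Z[W]\}).$$
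Apart from the constant $\epsilon$, the turnout and the vote counts are simple functions.

\begin{definition}
A \emph{quota} is a triple $(Z,\cW,\tau)$, where $Z$ is a contest with at least two members, $\cW\supseteq\cW_Z^0$ is a list of subspaces, and $\tau>0$ is rational. Its \emph{outsiders} are the $U\in Z$ that lie in no $Z[W]$ with $W\in\cW$. Its \emph{rules} are the linear inequalities
$$\tau/2\le\turn_Z(\nu)\le2\tau\qquad\text{and}\qquad\votes_Z(\nu,U)\le c\tau/4\quad\text{for each outsider }U.$$
For a list $\cK$ of quotas, a \emph{$\cK$-refutation} is a set of agreements and rules of quotas in $\cK$ that has no solution in $\cC$.
\end{definition}

A quota may have exponentially many rules. But they leave a constant factor of slack relative to Lemma~\ref{lem:election}, and this makes them easy to enforce.

\begin{lemma}\label{lem:finish}
Given a list $\cK$ of quotas and a list $\cS$ of agreements, we can find in polynomial time either a $\cK$-refutation or a point $\nu\in\cC$ that satisfies $\cS$ and has the following property. For each quota in $\cK$, with slot $a$, every outsider $U$ has $\bary(\nu_a)(U)\le r\epsilon$.
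\end{lemma}

\begin{proof}
Start with the set $\cH$ consisting of $\cS$ and the rules on turnout. In rounds $t=1,\dots,h$ do the following. For each quota $(Z,\cW,\tau)$, classify the $U\in Z$ by the numbers $\dim(U\cap W)$, where $W$ ranges over $\cW$ and the supports of $\nu^1_a,\dots,\nu^{t-1}_a$. From each class of outsiders pick one representative, using Fact~\ref{fact:patterns}, and add its rule to $\cH$. If $\cH$ has no solution in $\cC$, output it. Otherwise compute a solution $\nu^t$ by Lemma~\ref{lem:lp}. There are a constant number of rounds, so this takes polynomial time.

If all rounds succeed, output the average $\nu$ of the $\nu^t$. Fix a quota and an outsider $U$. Let $F_t$ be the intersection of $Z$ with all the sets $Z[W]$ that contain $U$, for $W$ in the supports of $\nu_a^1,\dots,\nu_a^t$. The representative $U'$ of $U$ in round $t$ lies in $F_{t-1}$. If $F_t=F_{t-1}$, then every $W$ in the support of $\nu^t_a$ that votes for $U$ also votes for $U'$, so $\votes_Z(\nu^t,U)\le c\tau/4$. There are at most $D$ other rounds, and in each of them $U$ gets at most $2\tau$ votes. Thus
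$$\votes_Z(\nu,U)\le\frac{c\tau}4+\frac{2\tau D}h\le\frac{c\tau}2\le c\,(\epsilon+\nu_a(A_Z)).$$
Now \eqref{eq:election} gives $\bary(\nu_a)(U)\le r\epsilon$.
\end{proof}

To set a quota we have to exempt the candidates that are doing well. The next lemma does so with a list whose length does not depend on the support of $\nu$. Without this, the linear programs could grow geometrically from one round to the next.

\begin{lemma}\label{lem:net}
Given $\nu$ and a contest $Z$ with at least two members, we can compute in polynomial time a \emph{net}: a list of at most $\kappa=\lceil\eta^{-1}r^2\ln p\rceil+1$ subspaces, such that each $U\in Z$ with $\votes_Z(\nu,U)>\eta\turn_Z(\nu)$ lies in $Z[W]$ for some $W$ in the list.
\end{lemma}

\begin{proof}
Classify these $U$ by their intersection dimensions with the support of $\nu_a$. There are at most $p^{r^2}$ classes, and Fact~\ref{fact:patterns} lists them. A random voter, drawn proportionally to $\nu_a$ on $A_Z$, covers each class with probability more than $\eta$. So the greedy choice covers at least an $\eta$ fraction of the remaining classes at every step.
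\end{proof}

\subsection{The Search}

The algorithm is a recursive procedure. Its inputs are a list $\cZ$ of contests, a list $\cK$ of quotas and a list $\cS$ of agreements. It either accepts or returns a $\cK$-refutation.

\medskip
\noindent\textsc{Search}$(\cZ,\cK,\cS)$:
\begin{enumerate}
\item Remove from $\cZ$ each contest with a single member $U$, and add the agreement at $U$ to $\cS$.
\item If $\cZ$ is empty, apply Lemma~\ref{lem:finish}. Accept if it finds a point, and otherwise return its refutation.
\item Set $\cH=\emptyset$, and $\cW_Z=\cW^0_Z$ for each $Z\in\cZ$. Then for rounds $t=1,2,\dots$:
\begin{enumerate}
\item[(a)] Let $\cC_t$ be the set of solutions of $\cH$ in $\cC$. If it is empty, return $\cH$.
\item[(b)] Find $\nu^t\in\cC_t$ that maximizes $\Phi(\nu)=\sum_{Z\in\cZ}\ln\turn_Z(\nu)$ up to an additive $1/100$.
\item[(c)] For each $Z\in\cZ$, add a net for $\nu^t$ and $Z$ to $\cW_Z$.
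\item[(d)] Let $\cK_t$ consist of the quotas $(Z,\cW_Z,\turn_Z(\nu^t))$ for $Z\in\cZ$. Let $\cZ_t$ consist of the nonempty sets $Z[W]$ with $Z\in\cZ$ and $W\in\cW_Z$, each at the slot of $Z$.
\item[(e)] Call \textsc{Search}$(\cZ_t,\cK\cup\cK_t,\cS)$. If it accepts, accept. Otherwise add to $\cH$ every constraint of its refutation that is an agreement or a rule of $\cK$.
\end{enumerate}
\end{enumerate}

Step (b) is a linear program, once we replace $\ln$ on $[\epsilon,M+\epsilon]$ by a concave piecewise linear approximation with polynomially many pieces. The heart of the analysis is that the loop is short.

\begin{lemma}\label{lem:rounds}
If $\cZ$ has $N$ contests, then Step 3 runs for at most $(2N\log p\log M)^{O(1)}$ rounds.
\end{lemma}

\begin{proof}
We will find a round $s$ whose refutation is satisfied by an average of later iterates, which is absurd. Put
$$B=N(h\kappa+1)^D,\qquad T=(2B+2)^h,\qquad R=N\ln(1+M/\epsilon),$$
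and suppose that more than $(100R+2)T$ rounds end with a refutation in Step (e).

\medskip\noindent\emph{The turnouts stabilize.} The sets $\cC_t$ are convex and decreasing. So $\max_{\cC_t}\Phi$ is non-increasing, and it stays in an interval of length $R$. Hence there is an interval $I_0$ of $T$ consecutive rounds over which it falls by at most $1/100$. For $s\le t$ in $I_0$, both $\Phi(\nu^s)$ and $\Phi(\nu^t)$ are within $1/50$ of $\max_{\cC_s}\Phi$, and the midpoint of $\nu^s$ and $\nu^t$ lies in $\cC_s$. Therefore
$$\sum_{Z\in\cZ}\ln\frac{\turn_Z(\nu^s)+\turn_Z(\nu^t)}{2\sqrt{\turn_Z(\nu^s)\turn_Z(\nu^t)}}\ \le\ \frac1{50}\ <\ \ln\frac3{2\sqrt2}.$$
All terms are nonnegative, so within $I_0$ any two turnouts of the same contest differ by a factor of at most two.

\medskip\noindent\emph{Choosing the rounds.} Say that a subset $F$ of a contest $Z$ is \emph{absorbed} in round $t$ if $F\subseteq Z[W]$ for some $W$ in the list $\cW_Z$ after Step (c) of that round. Once absorbed, $F$ stays absorbed. The set $Z$ itself is never absorbed.

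We choose rounds $t_1>\dots>t_h$ and intervals $I_0\supset I_1\supset\dots\supset I_h$, working backwards in time. Let $t_k$ be the last round of $I_{k-1}$. Let $\mathcal F_k$ be the collection of all pairs $(Z,F)$ where $F$ is a nonempty intersection of sets $Z[W]$, with each $W$ taken from the nets for $Z$ in rounds $t_1,\dots,t_k$. Each such intersection needs at most $D$ sets, so $|\mathcal F_k|\le B$. The rounds in which they are first absorbed cut $I_{k-1}\setminus\{t_k\}$ into at most $B+1$ intervals. Let $I_k$ be the longest. Then each member of $\mathcal F_k$ is absorbed either throughout $I_k$ or nowhere in $I_k$. By induction $|I_k|\ge(2B+2)^{h-k}$. Pick any $s\in I_h$, and let
$$\bar\nu=\frac1h\sum_{k=1}^h\nu^{t_k}.$$

\medskip\noindent\emph{The average splits the vote.} Consider a quota $(Z,\cW,\tau)$ in $\cK_s$. Every $\turn_Z(\nu^{t_k})$ lies in $[\tau/2,2\tau]$, so $\bar\nu$ obeys the rules on turnout. Now fix an outsider $U$ of this quota. Let $F_k$ be the intersection of $Z$ with all the sets $Z[W]$ that contain $U$, for $W$ in the nets of rounds $t_1,\dots,t_k$. In particular $F_0=Z$.

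Since $F_k$ contains an outsider, it is not absorbed in round $s$. For $k<h$, both $s$ and $t_{k+1}$ belong to $I_k$, so $F_k$ is not absorbed in round $t_{k+1}$ either. Suppose that $\votes_Z(\nu^{t_{k+1}},U)>\eta\turn_Z(\nu^{t_{k+1}})$. Then the net of round $t_{k+1}$ contains a $W$ with $U\in Z[W]$. We just saw that $F_k\not\subseteq Z[W]$, and so $F_{k+1}\subsetneq F_k$. This can happen for at most $D$ values of $k$. Consequently
$$\votes_Z(\bar\nu,U)\le2\tau\left(\eta+\frac Dh\right)=\frac{c\tau}4.$$

So $\bar\nu$ satisfies every rule of $\cK_s$. All the $t_k$ come after $s$, so $\bar\nu$ also lies in $\cC_{s+1}$. Thus $\bar\nu\in\cC$ satisfies the entire refutation returned in round $s$, a contradiction.
\end{proof}

\subsection{Proof of the Main Theorem}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a random prime $p$ whose length is a sufficiently large polynomial. By Lemma~\ref{lem:prime}, with probability at least $9/10$ the instance is in the null cone exactly when it is unstable over $\F_p$. For each slot and each proper nonzero dimension, form the contest containing all subspaces of that dimension. Run \textsc{Search} on these contests with no quotas and no agreements. Report that $v$ is in the null cone if it accepts.

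\medskip\noindent\emph{Correctness.} A refutation returned by the top call consists of agreements only. So in that case $v$ is not unstable over $\F_p$.

For the other case, every call satisfies the following invariant. For each slot $a$ and proper nonzero subspace $U$, either $U$ belongs to a contest of $\cZ$ at $a$, or $U$ is an outsider of a quota of $\cK$ at $a$, or the agreement at $U$ is in $\cS$. This holds at the top call, and Steps 1 and 3(d) preserve it. Acceptance originates in a call where $\cZ$ is empty. There the point given by Lemma~\ref{lem:finish} satisfies the hypothesis of Lemma~\ref{lem:round}, so $v$ is unstable over $\F_p$.

\medskip\noindent\emph{Running time.} Families shrink strictly at each level, so the recursion has depth at most $D$. By Lemma~\ref{lem:rounds}, a call with $N$ contests runs for some number $T'$ of rounds that is polynomial in $N$ and the input length. It passes at most $N(r+\kappa T')$ contests to each subcall. These bounds do not depend on the sizes of the linear programs. By induction from the top, there are polynomially many calls, each with polynomially many contests, quotas, listed subspaces and agreements.

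The number of constraints generated in Lemma~\ref{lem:finish} is polynomial in these counts. By induction from the bottom, every set $\cH$ has polynomially many constraints. The only computed rational numbers that enter the linear programs of a call are the values $\tau$ inherited from its ancestors. The depth is constant, so all numbers have polynomial length. Every step therefore takes polynomial time.
\end{proof}

We end with the consequences for moment polytopes. The \emph{moment polytope} $\Delta(v)$ is the closure of the set of sorted spectra of gradients of $\log\|(g,z)\cdot v\|$. We write its points as $\lambda=(\lambda_0,\lambda_1,\lambda_2,\dots)$, where $\lambda_0\in\mathbb R^m$ and $\lambda_{i,1}\ge\dots\ge\lambda_{i,r_i}$. For a tensor $\psi\in E_1\otimes\dots\otimes E_n$ this is the \emph{entanglement polytope}. It describes the one-party marginals that can be approached by invertible local operations \cite{BFG18}. A \emph{matrix product state} is a tensor $\psi$ presented as the contraction of tensors $A_j\in B_{j-1}\otimes E_j\otimes B_j^*$, where $B_0=B_n=\C$.

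\begin{cor}\label{cor:polytope}
Fix $r$ and $q$. For a rational point $\lambda$ written in binary, we can decide in randomized polynomial time
\begin{enumerate}
\item[(a)] whether $\lambda\in\Delta(v)$, for an $(r,q)$-instance $v$;
\item[(b)] whether $\lambda\in\Delta(\psi)$, for a nonzero matrix product state given by integer tensors $A_j$ with all $\dim E_j,\dim B_j\le r$.
\end{enumerate}
\end{cor}

\begin{proof}
First we observe that Theorem~\ref{thm:main} handles products of norms. Let $u_0,\dots,u_K$ be instances for the same group $G$, and let $w_0,\dots,w_K$ be positive integers. Adjoin $K$ copies of $\C^*$, where the $k$th scales $u_k$ by $z^{w_0}$ and $u_0$ by $z^{-w_k}$. These scalings preserve $\prod_k\|u_k\|^{w_k}$ and can make all the norms equal. So this product has infimum zero over $G$ exactly when $(u_0,\dots,u_K)$ is in the null cone of the larger group.

For (a) we use the shifting theorem of Ness, Mumford and Brion \cite{Ness,Brion,BFG19}. For bases $(e_{i,b})$ of the spaces $E_i$, consider
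\begin{equation}\label{eq:shift}
\inf_{(g,z)\in G}\ \|(g,z)\cdot v\|\;|z|^{-\lambda_0}\prod_i\prod_{0<s<r_i}\|g_i\cdot(e_{i,1}\wedge\dots\wedge e_{i,r_i-s})\|^{\lambda_{i,s}-\lambda_{i,s+1}}.
\end{equation}
The theorem says that if $\lambda\notin\Delta(v)$ then \eqref{eq:shift} is zero for all bases, and if $\lambda\in\Delta(v)$ then it is positive for generic bases. After clearing denominators, \eqref{eq:shift} is a product of the kind above, with blocks of order at most $\max(q,r)$.

Random integer bases with polynomially many bits are generic enough. Indeed, the bad bases lie in a union, over $2^{\poly}$ unstable supports, of projections of solution sets of systems like those in Lemma~\ref{lem:prime}. When $\lambda\in\Delta(v)$, none of these projections is dense. By B\'ezout's inequality \cite{Heintz} their union lies in a hypersurface of degree $2^{\poly}$, and the Schwartz--Zippel lemma applies.

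For (b), let $\prod_j\SL(B_j)$ act on the $A_j$. We claim that over this group
$$\|\psi\|\ \le\ \inf\prod_j\|A_j\|\ \le\ r^{n/2}\|\psi\|.$$
The first inequality is Cauchy--Schwarz. For the second, note that rescaling the norm on an inner space $B_j$ does not change the product. So we may choose any Hermitian norms on $B_1,\dots,B_{n-1}$. View $A_j$ as a map $B_j\to B_{j-1}\otimes E_j$, and successively define $\|u\|^2=\|A_ju\|^2+t\sum_b|u_b|^2$ on $B_j$. Then each $A_j$ with $j<n$ is a contraction, so $\|A_j\|\le\sqrt r$. Moreover $\|A_n\|\to\|\psi\|$ as $t\to0$. This proves the claim, which applies equally to $g\cdot\psi$. So in \eqref{eq:shift} we may replace $\|g\cdot\psi\|$ by a product of $n$ norms of bounded blocks, take the infimum over the $\SL(B_j)$ as well, and proceed as in (a).
\end{proof}

\appendix

\section{Lower Bounds on the Distance to a Solution}
\label{app:far}

One might suspect that small blocks make the problem easy by keeping the solution close to the origin. The following example shows that they do not.

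\begin{thm}
For each $n\ge1$ there is a $(2,3)$-instance $v$ of size polynomial in $n$, with $\|v\|=O(\sqrt n)$, that lies in the null cone and has the following properties.
\begin{enumerate}
\item[(a)] If $\|(g,z)\cdot v\|\le1$, then some $g_i\in\SL_2$ moves the origin of hyperbolic space by $\Omega(2^n)$.
\item[(b)] In every solution of \eqref{eq:unstable} over $\C$, some $x_i$ is supported on the line through $(1,2^{2^n})$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $E_0,\dots,E_n=\C^2$ and $v_0=(1,2)\in E_0$. For $k\ge1$ let $v_k:E_{k-1}\otimes E_{k-1}\to E_k$ be coordinatewise multiplication. This is a block of order three, since $E^*\cong E$ for $\SL_2$. Attach a torus as in the proof of Corollary~\ref{cor:polytope}, with $w_k=2^{n-k}$. Its characters satisfy $\sum_kw_k\omega_k=0$ and no other independent relation. So a positive multiple of $x$ extends to a solution of \eqref{eq:unstable} exactly when $\sum_kw_k\ord_{v_k}(x)>0$.

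Let $u_k=(1,2^{2^k})$, so that $u_0=v_0$ and $u_k=v_k(u_{k-1},u_{k-1})$. Let $x_k$ be the line through $u_k$ with weight one, so that all heights are $\pm1/2$. Then $\ord_{v_0}=1/2$. For $k\ge1$ we have $\ord_{v_k}\ge-1/2$, because the only coefficient of height $-3/2$ vanishes. The weighted sum of orders is at least $1/2$, so $v$ is in the null cone.

For any $g$ and any $x$, induction along the recurrence for $u_k$ gives
$$\|g_nu_n\|\le\prod_k\|g\cdot v_k\|^{w_k}\qquad\text{and}\qquad\ord_{u_n}(x_n)\ge\sum_kw_k\ord_{v_k}(x).$$
The product is unchanged by the torus. So $\|(g,z)\cdot v\|\le1$ forces $\|g_nu_n\|\le1$, and hence $\|g_n^{-1}\|\ge2^{2^n}$. This proves (a). For (b), a vector in the plane has positive order only if it spans the line of the filtration.
\end{proof}

\end{document}
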